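\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}

\numberwithin{equation}{section}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Removing the Logarithm from \\ $\ell_p$ Row Sparsification for $p>3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every real $p>3$, any matrix $A$ with $n$ columns has a reweighted subset of $O_p(n^{p/2}\epsilon^{-2}\log^3(2/\epsilon))$ rows that preserves $\|Ax\|_p$ within a factor of $1\pm\epsilon$ for all $x$. The subset is found in randomized polynomial time, by repeatedly setting aside a bundle of rows and discarding a constant fraction of the others. The dependence on $n$ is optimal. Hence the logarithmic factor in the theorem of Bourgain, Lindenstrauss and Milman on embedding subspaces of $L_p$ into $\ell_p^N$ is unnecessary for all $p>3$, as was known for even integers. For $2<p\le 3$ we reduce this factor but do not remove it.
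\end{abstract}

\section{Introduction}

Many computations access a tall matrix $A\in\R^{m\times n}$ only through the values $\|Ax\|_p$. An $\ell_p$ sparsifier of $A$ is a small set of rescaled rows that preserves all these values within a factor of $1\pm\epsilon$. When $p=2$ and $A$ is the incidence matrix of a graph, this is a spectral sparsifier. For other $p$, sparsifiers are coresets for $\ell_p$ regression, and they embed $n$-dimensional subspaces of $L_p$ into $\ell_p^N$ with $N$ small.

For $p>2$ and constant $\epsilon$, some matrices require $\Omega(n^{p/2})$ rows \cite{BDGJN77,FLM77}. In 1989, Bourgain, Lindenstrauss and Milman \cite{BLM89} proved that $O(n^{p/2}\log n)$ rows always suffice. Whether the logarithm is needed is a long-standing question in the local theory of Banach spaces; see the survey \cite{JS01}. It is the subject of this paper.

{\bf Background on $\ell_p$ sparsification.} The classical upper bounds apply the change of density of Lewis \cite{Lewis78} and then choose rows at random \cite{BLM89,Talagrand90}. Cohen and Peng \cite{CP15} turned them into efficient algorithms. For $p>2$, Woodruff and Yasuda \cite{WY23} obtained $n^{p/2}\epsilon^{-2}\,\mathrm{polylog}(n/\epsilon)$ rows by sampling. These methods make independent choices, and they pay a logarithm for a union bound.

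The logarithm has been removed for some exponents. Batson, Spielman and Srivastava \cite{BSS12} did so for $p=2$. Schechtman \cite{Schechtman11} deduced the bound $O(n^{p/2}/\epsilon^2)$ for even integers $p$, for which $\ip{a}{x}^p$ is a quadratic form in the tensor $x^{\otimes p/2}$. At the other end of the range, Reis and Rothvoss \cite{RR26} recently obtained sparsifiers of size linear in $n$ for $p=1$. To our knowledge, no bound of the form $o(n^{p/2}\log n)$ was known for any $p>2$ that is not an even integer.

Our algorithm shares its outline, and the term bundle, with the graph sparsification algorithm of Koutis \cite{Koutis14}. The latter sets aside a bundle of spanners, which certifies that every other edge is unimportant. It then discards a constant fraction of the other edges and repeats. Repeated halving is also the basis of Talagrand's earlier argument for $p=1$ \cite{Talagrand90}. Reis and Rothvoss \cite{RR20} showed for $p=2$ that the logarithm disappears when the halving is done by a partial coloring.

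\textbf{In this work.} We give a randomized polynomial time algorithm that, for any $p>2$, returns a sparsifier with
$$
 O_p\!\left(\frac{n^{p/2}}{\epsilon^2}\Big(\Lambda(n)+\log^3\frac2\epsilon\Big)\right)
 \ \text{rows, where}\quad
 \Lambda(n)=\begin{cases} 1 & p>3,\\ (\log\log 4n)^2 & p=3,\\ (\log 2n)^{3-p} & 2<p<3.\end{cases}
$$
This settles the dependence on $n$ for every $p>3$. For $2<p\le3$ it improves on \cite{BLM89}, but a gap remains.

The main step is to ensure that the rows outside our bundle, besides being unimportant, interact only \emph{locally}. For each accuracy $t$ we construct one matrix with $2^{O(1/t)}$ nonzeros per column, for fixed $\epsilon$, such that every normalized vector $Ax$ is entrywise $O(t)$-close to a combination of $O(1/t^2)$ of its columns. Such a combination splits into connected pieces with disjoint supports. The number of possible pieces of a given size is only linear in $m$, so a partial coloring can balance all of them at once. The pieces of one vector take $O(1/t^3)$ bits to describe, apart from their starting points, while coordinates of magnitude $t$ can tolerate about $1/t^p$ bits. This is where the condition $p>3$ comes from.

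\section{Background}

\textbf{Conventions.} We fix $p>2$. The letter $C$ denotes a constant that depends only on $p$ and may change from line to line; $O(\cdot)$ hides such constants. Logarithms are in base 2. Running times count operations on real numbers.

\textbf{Sparsifiers.} Let $A$ have rows $a_1,\ldots,a_m\in\R^n$. We may assume that the rows are nonzero and span $\R^n$. An \emph{$\epsilon$-sparsifier} of $A$ is a matrix $\tilde A$ formed by positive multiples of some of the rows of $A$, such that
$$
 (1-\epsilon)\|Ax\|_p^p\le\|\tilde Ax\|_p^p\le(1+\epsilon)\|Ax\|_p^p\qquad\text{for all }x\in\R^n .
$$

\textbf{Lewis weights.} We measure the importance of a row as follows.

\begin{theorem}[\cite{Lewis78,CP15}]\label{th:lewis}
One can compute in polynomial time weights $w_i>0$ with $\sum_i w_i\le 2n$, such that the matrix $Q=\sum_i w_i^{1-2/p}a_ia_i^T$ satisfies $a_i^TQ^{-1}a_i\le w_i^{2/p}$ for all $i$.
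\end{theorem}

The exact Lewis weights sum to $n$ and give equality. Any overestimates within a factor of 2 have the stated properties, because $Q$ is monotone in the weights.

\textbf{Partial colorings.} We use the Edge-Walk algorithm of Lovett and Meka, started at the origin.

\begin{theorem}[\cite{LM15}]\label{th:walk}
Let $v_1,\ldots,v_r\in\R^d$, let $0<\delta<1/10$, and let $c_1,\ldots,c_r\ge 0$ satisfy $\sum_j e^{-c_j^2/16}\le d/16$. In time polynomial in $d$, $r$ and $1/\delta$, Edge-Walk outputs a random $\sigma\in\R^d$ such that:
\begin{itemize}
\item[(a)] With probability at least $1/10$, we have $\sigma\in[-1,1]^d$, at least $d/2$ coordinates satisfy $|\sigma_i|\ge1-\delta$, and $|\ip{\sigma}{v_j}|\le c_j\|v_j\|_2$ for all $j$.
\item[(b)] For every fixed $v\in\R^d$ and $c>0$, we have $\Pr[\,|\ip{\sigma}{v}|>c\|v\|_2\,]\le 2e^{-c^2/C_0}$, where $C_0$ is an absolute constant.
\end{itemize}
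\end{theorem}

Part (a) is their partial coloring lemma. Part (b) holds because the walk takes $O(1/\gamma^2)$ steps, for a step size $\gamma$, and each step is conditionally a centered Gaussian with covariance at most $\gamma^2$ times the identity.

\textbf{Light rows and test vectors.} The density of $A$ is
$$
 \lambda=\frac{m}{4(2n)^{p/2}},
$$
and we assume that $\lambda\ge2$. Put $\theta=8n/m$. Row $i$ is \emph{heavy} if $w_i>\theta$, and \emph{light} otherwise. The set $J$ of light rows has size at least $3m/4$.

A \emph{test vector} is a vector $y=(\ip{a_i}{x})_{i\in J}$ where $\|Ax\|_p^p=\lambda$. Let $\bar a_i=\theta^{-1/p}Q^{-1/2}a_i$ and $\bar x=\theta^{1/p}Q^{1/2}x$. H\"older's inequality gives $x^TQx\le(2n)^{1-2/p}\|Ax\|_p^2$, and so $\|\bar x\|_2^p\le\theta(2n)^{p/2-1}\lambda=1$. Therefore, for every test vector and every $i\in J$,
\begin{equation}\label{eq:test}
 y_i=\ip{\bar a_i}{\bar x},\qquad \|\bar a_i\|_2\le1,\qquad\|\bar x\|_2\le1,\qquad\|y\|_p^p\le\lambda .
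\end{equation}

By (\ref{eq:test}), the Gram matrix of the $\bar a_i$ dominates $yy^T$ for every test vector $y$. However, the number of large entries in a column of that matrix can grow with $n$. The next lemma gives a substitute whose columns are bounded independently of $n$.

\begin{lemma}\label{lem:kernel}
For every integer $L\ge1$ there is a matrix $M\in[-1,1]^{J\times J}$ such that:
\begin{itemize}
\item[(a)] $\sum_{i}|M_{ij}|^p\le\lambda 2^{pL}$ for every $j\in J$.
\item[(b)] $\ip{c}{y}^2\le 2\,c^TMc+10\|c\|_1^2/L^2$ for every $c\in\R^J$ and every test vector $y$.
\end{itemize}
The matrix can be computed in time polynomial in $m$ and $L$.
\end{lemma}

\begin{proof}
Consider the seminorm $\nu(z)=(\lambda^{-1}\sum_{i\in J}|\ip{\bar a_i}{z}|^p)^{1/p}$. For $j\in J$ and $1\le l\le L+1$, let $b_j^l$ be the minimizer over $b\in\R^n$ of
$$
 \tfrac12\|\bar a_j-b\|_2^2+2^{-l}\nu(b),
$$
and let $\beta_j^l=2^{-l}\nu(b_j^l)$. By optimality, $\bar a_j-b_j^l$ is a subgradient of $2^{-l}\nu$ at $b_j^l$. This means that
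\begin{equation}\label{eq:prox}
 \ip{\bar a_j-b_j^l}{b_j^l}=\beta_j^l\qquad\text{and}\qquad|\ip{\bar a_j-b_j^l}{z}|\le2^{-l}\nu(z)\quad\text{for all }z .
\end{equation}
The equality gives $0\le\beta_j^l\le\|b_j^l\|_2-\|b_j^l\|_2^2$. Hence $\|b_j^l\|_2\le1$ and $\nu(b_j^l)\le2^{l-2}$. Using the equality for $l$ and the inequality for $l+1$, we get
$$
 \|b_j^{l+1}\|_2^2-\|b_j^l\|_2^2\ \ge\ 2\ip{b_j^{l+1}-b_j^l}{b_j^l}\ =\ 2\beta_j^l-2\ip{\bar a_j-b_j^{l+1}}{b_j^l}\ \ge\ \beta_j^l .
$$
Summing over $l$ shows that $\sum_{l=1}^L\beta_j^l\le1$. We now define
$$
 u_j=\frac1{L^2}\sum_{l,l'=1}^L b_j^{\min(l,l')}\qquad\text{and}\qquad M_{ij}=\ip{\bar a_i}{u_j}.
$$
Since $u_j$ is a convex combination of $b_j^1,\ldots,b_j^L$, we have $\|u_j\|_2\le1$ and $\nu(u_j)\le2^{L-2}$. So the entries of $M$ lie in $[-1,1]$, and (a) holds.

For (b) we may assume that $\|c\|_1=1$. Let $a=\sum_jc_j\bar a_j$, $B_l=\sum_jc_jb_j^l$ and $\beta_l=\sum_j|c_j|\beta_j^l$. Then $\sum_{l=1}^L\beta_l\le1$ and $\nu(B_l)\le2^l\beta_l$. By (\ref{eq:prox}),
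\begin{equation}\label{eq:avg}
 |\ip{a-B_l}{z}|\le2^{-l}\nu(z)\quad\text{for all }z .
\end{equation}
In particular, for $l\le l'$ we have $\ip{B_{l'}}{B_l}\le\ip{a}{B_l}+2^{l-l'}\beta_l$. Summing over all ordered pairs of indices,
$$
 \Big\|\sum_{l=1}^LB_l\Big\|_2^2\ \le\ \sum_{l,l'=1}^L\ip{a}{B_{\min(l,l')}}+3\sum_{l=1}^L\beta_l\ \le\ L^2\,c^TMc+3 .
$$
For a test vector we have $\ip{c}{y}=\ip{a}{\bar x}$, with $\|\bar x\|_2\le1$ and $\nu(\bar x)\le1$. Summing (\ref{eq:avg}) over $l$ with $z=\bar x$ gives $L|\ip{c}{y}|\le\|\sum_lB_l\|_2+1$. Hence $L^2\ip{c}{y}^2\le2L^2c^TMc+8$, which is (b) with 8 in place of 10.

The slack in (a) and (b) allows us to replace each $u_j$ by any vector of the unit ball within distance $1/(mL^2)$ of it. The objectives defining the $b_j^l$ are $1$-strongly convex, so the ellipsoid method finds such vectors in polynomial time.
\end{proof}

\textbf{Lists of columns.} For each \emph{scale} $k\ge1$ let $t_k=2^{-k}$ and $L_k=8/t_k$, and fix a matrix $M^k$ given by Lemma~\ref{lem:kernel} for $L=L_k$. Let $S^k$ be obtained from $(M^k+(M^k)^T)/2$ by setting to zero all entries of absolute value at most $t_k^2/4$. A \emph{$k$-list} $\Gamma$ is a multiset of at most $4^{k+1}$ pairs $(j,s)$, each consisting of an index $j\in J$ and a sign $s=\pm1$. It defines the vector
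$$
 z_k(\Gamma)=t_k\sum_{(j,s)\in\Gamma}s\,S^ke_j .
$$

The perceptron argument, which was used in a similar way by Zhang \cite{Zhang02} to bound covering numbers, now gives the following.

\begin{corollary}\label{cor:list}
For every test vector $y$, scale $k$ and set $T\subseteq J$, there is a $k$-list $\Gamma$ with indices in $T$ such that $|y_i-z_k(\Gamma)_i|\le2t_k$ for all $i\in T$.
\end{corollary}

\begin{proof}
Write $t=t_k$ and $R=(M^k+(M^k)^T)/2$. Start from $c=0$. As long as some $i\in T$ has $|y_i-(Rc)_i|>t$, let $s$ be the sign of $y_i-(Rc)_i$, add $(i,s)$ to the list, and add $st\,e_i$ to $c$. Each step increases $\Phi(c)=2\ip{c}{y}-c^TRc$ by at least $2t^2-t^2R_{ii}\ge t^2$. After $4/t^2$ steps we would have $\Phi(c)\ge4$ and $\|c\|_1\le4/t$. But then Lemma~\ref{lem:kernel}(b) gives
$$
 \Phi(c)\le2\ip{c}{y}-\tfrac12\ip{c}{y}^2+5\|c\|_1^2/L_k^2\le2+5/4 ,
$$
a contradiction. So the process stops earlier. Replacing $R$ by $S^k$ changes each entry of $Rc$ by at most $\|c\|_1t^2/4\le t$.
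\end{proof}

\section{Row Sparsification}

\subsection{Bundle Construction}

Lemma~\ref{lem:kernel} controls the columns of $M^k$. The bundle removes the few indices whose rows of $M^k$ are large.

\begin{definition}
A light row $i$ is \emph{crowded} at scale $k$ if $\sum_j|M^k_{ij}|^p>2^{k+1}\lambda2^{pL_k}$. The \emph{bundle} of $A$ consists of the heavy rows and the rows that are crowded at some scale. We denote by $I$ the set of rows outside the bundle. The graph $G_l$ has vertex set $I$, and joins distinct $i$ and $j$ if $S^k_{ij}\neq0$ for some $k\le l$.
\end{definition}

\begin{lemma}\label{lem:bundle}
The bundle can be computed in polynomial time, and $|I|\ge3m/8$. The maximum degree $D_l$ of $G_l$ satisfies
$$
 \log(D_l+1)\le C\big(\min(2^l,\log m)+\log\lambda\big).
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:kernel}(a) and Markov's inequality, at most $|J|/2^{k+1}$ rows are crowded at scale $k$. So $|I|\ge|J|/2$. Since $|M^k_{ij}|\le1$, no row is crowded at a scale with $2^k>\log m$, and these scales need not be computed.

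For $i\in I$, the $p$-th powers of the absolute values in row $i$ of $S^k$ sum to at most $2^{k+1}\lambda2^{pL_k}$. So this row has at most $(4/t_k^2)^p\,2^{k+1}\lambda2^{pL_k}\le\lambda2^{C2^k}$ nonzeros. Summing over $k\le l$ gives $D_l\le\lambda2^{C2^l}$. We also have $D_l+1\le m$.
\end{proof}

\subsection{Sampling Outside the Bundle}

We first describe the vectors that the sampling has to balance. For $k\ge4$ let
$$
 \phi_k(s)=\min(|s|,16t_k)^p-\min(|s|,8t_k)^p .
$$
This function vanishes for $|s|\le8t_k$, is bounded by $Ct_k^p$, and is $Ct_k^{p-1}$-Lipschitz. For $|s|\le1$ we have $\sum_{k\ge4}\phi_k(s)=|s|^p$. For a $k$-list $\Gamma$ let
$$
 T(\Gamma)=\{i\in I:\ |z_k(\Gamma)_i|>4t_k\}.
$$

\begin{definition}
Let $4\le k\le l$. A \emph{$(k,l)$-pattern} is a triple $P=(\Gamma,\Gamma',\Gamma'')$, where
\begin{itemize}
\item $\Gamma$ is a $k$-list with indices in $I$, and $|T(\Gamma)|\le\lambda2^{pk}$;
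\item $\Gamma'$ is an $(l-1)$-list and $\Gamma''$ is an $l$-list, both with indices in $T(\Gamma)$.
\end{itemize}
Its vector $v_P\in\R^I$ is zero outside $T(\Gamma)$, and for $i\in T(\Gamma)$ it is given by
$$
 (v_P)_i=\phi_k\big(z_l(\Gamma'')_i\big)-\phi_k\big(z_{l-1}(\Gamma')_i\big).
$$
Two indices are \emph{linked} if their distance in $G_l$ is at most 3. The pattern is \emph{connected} if $\Gamma$ is nonempty and its indices form a connected set under this relation.
\end{definition}

Informally, $\Gamma$ locates the coordinates of magnitude at least about $t_k$, and $\Gamma',\Gamma''$ give their values at two consecutive accuracies. For a sufficiently large constant $C_1$, we define the \emph{length} of $P$ as
$$
 H(P)=|\Gamma|\,h_l+(|\Gamma'|+|\Gamma''|)\,g_k,
$$
where
$$
 h_l=C_1\big(l+\min(2^l,\log m)+\log\lambda\big),\qquad g_k=C_1(k+\log\lambda).
$$
A pattern is \emph{short} if $H(P)\le\log m$.

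\begin{lemma}\label{lem:split}
For every pattern $P$ there are connected patterns $P_1,\ldots,P_r$ whose vectors have disjoint supports, such that $v_P=\sum_av_{P_a}$ and $H(P)=\sum_aH(P_a)$.
\end{lemma}

\begin{proof}
Split $\Gamma$ into lists $\Gamma_1,\ldots,\Gamma_r$ according to the connected components of its indices. If $i\in I$ and $z_k(\Gamma_a)_i\ne0$, then $i$ is within distance 1 in $G_l$ of an index of $\Gamma_a$. This can hold for only one $a$. So $T(\Gamma)$ is the disjoint union of the sets $T(\Gamma_a)$.

Let $\Gamma'_a$ and $\Gamma''_a$ consist of the pairs of $\Gamma'$ and $\Gamma''$ whose index lies in $T(\Gamma_a)$. Then $P_a=(\Gamma_a,\Gamma'_a,\Gamma''_a)$ is a connected pattern, and the lengths add up to $H(P)$. For $a\ne b$ there is no edge of $G_l$ between $T(\Gamma_a)$ and $T(\Gamma_b)$, since it would link an index of $\Gamma_a$ to one of $\Gamma_b$. Hence on $T(\Gamma_a)$ we have $z_{l-1}(\Gamma')=z_{l-1}(\Gamma'_a)$ and $z_l(\Gamma'')=z_l(\Gamma''_a)$, and so $v_P=v_{P_a}$ on this set.
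\end{proof}

We count connected patterns in the same way that components are counted in Beck's algorithmic local lemma \cite{Beck91}. Only the first index ranges over all of $I$.

\begin{lemma}\label{lem:count}
We have $\sum_P2^{-H(P)}\le|I|$, where the sum is over all connected $(k,l)$-patterns for all $4\le k\le l$. The short connected patterns and their vectors can be listed in polynomial time.
\end{lemma}

\begin{proof}
Fix $k$, $l$, $q=|\Gamma|\ge1$ and $q'=|\Gamma'|+|\Gamma''|$, and let $H=qh_l+q'g_k$. Order $\Gamma$ so that every index after the first is linked to an earlier one. Such an index is specified by the position of the earlier one and a walk of length at most 3 in $G_l$. A pair of $\Gamma'$ or $\Gamma''$ is specified by its list, its sign and an element of $T(\Gamma)$. So the number of connected patterns with these parameters is at most
$$
 |I|\cdot\big(2\cdot4^{k+1}(D_l+1)^3\big)^q\cdot\big(4\lambda2^{pk}\big)^{q'}\ \le\ |I|\cdot2^{H/2},
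$$
by Lemma~\ref{lem:bundle} and the choice of $C_1$. Since $h_l\ge C_1l$ and $g_k\ge C_1$, the sum of $2^{-H/2}$ over all $(k,l,q,q')$ is at most 1 for large $C_1$. This proves the first claim.

A short connected pattern has $h_l\le\log m$, which forces $2^l\le\log m$. So the matrices that it uses are computable in polynomial time. There are $\mathrm{polylog}(m)$ possible tuples $(k,l,q,q')$, and for each we enumerate the at most $m^{3/2}$ specifications above.
\end{proof}

Algorithm~\ref{alg:sample} performs one round of sampling. In it, $C_2$ is a sufficiently large absolute constant.

\begin{algorithm}[h]
\underline{Input:} Matrix $A$ with $m$ rows and density $\lambda\ge2$

\underline{Output:} Matrix $\tilde A$
\begin{algorithmic}[1]
\STATE Compute the bundle of $A$, and list the short connected patterns $P$
\STATE Run Edge-Walk in $\R^I$ on their vectors $v_P$, with $c_P=C_2\sqrt{H(P)}$ and $\delta=1/m$; repeat until the output $\sigma$ has the properties in Theorem~\ref{th:walk}(a)
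\STATE Round every $\sigma_i$ with $|\sigma_i|\ge1-\delta$ to its sign
\STATE If $\sigma$ has fewer entries equal to $-1$ than to $+1$, replace it by $-\sigma$
\STATE Return the bundle together with the rows $(1+\sigma_i)^{1/p}a_i$, for $i\in I$ with $\sigma_i\ne-1$
\end{algorithmic}
\caption{\textsc{LocalSample}}\label{alg:sample}
\end{algorithm}

\begin{theorem}\label{th:sample}
\textsc{LocalSample} runs in expected polynomial time and returns at most $29m/32$ rows. With probability at least $1-10/m^3$, its output is an $\eta$-sparsifier of $A$ for
$$
 \eta=C\sqrt{\frac{\Lambda(n)+\log^3\lambda}{\lambda}} .
$$
\end{theorem}

\begin{proof}
Every connected pattern has $H(P)\ge1$. So for large $C_2$, Lemma~\ref{lem:count} gives $\sum_Pe^{-c_P^2/16}\le|I|/16$. Theorem~\ref{th:walk} applies, and step 2 takes at most 10 runs in expectation. At least $|I|/4\ge3m/32$ rows are discarded.

Next consider the connected patterns that are not short. By Theorem~\ref{th:walk}(b), for large $C_2$, a single run gives $|\ip{\sigma}{v_P}|>C_2\sqrt{H(P)}\|v_P\|_2$ for one of them with probability at most
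$$
 \sum_{H(P)>\log m}2^{-5H(P)}\le m^{-4}\sum_P2^{-H(P)}\le m^{-3}.
$$
Conditioning on the run being accepted multiplies this by at most 10. So with probability at least $1-10/m^3$, the vector $\sigma$ of step 2 satisfies
\begin{equation}\label{eq:balanced}
 |\ip{\sigma}{v_P}|\le C_2\sqrt{H(P)}\,\|v_P\|_2
\end{equation}
for all connected patterns. We assume this from now on. By Lemma~\ref{lem:split} and the Cauchy--Schwarz inequality, (\ref{eq:balanced}) then holds for \emph{all} patterns.

Fix a test vector $y$ and a scale $k\ge4$. Let $\Gamma$ be the $k$-list given by Corollary~\ref{cor:list} for the set $I$, and let $T=T(\Gamma)$. For $i\in I\setminus T$ we have $|y_i|\le6t_k$, so $\phi_k(y_i)=0$. For $i\in T$ we have $|y_i|>2t_k$, so $|T|\le\lambda2^{pk}$ by (\ref{eq:test}).

Let $k^*=k+\lceil\log(\lambda2^{pk})\rceil$. For $k\le l\le k^*$ let $\Gamma^l$ be the $l$-list given by Corollary~\ref{cor:list} for the set $T$, and let $\Gamma^{k-1}$ be empty. Each $P^l=(\Gamma,\Gamma^{l-1},\Gamma^l)$ is a $(k,l)$-pattern. The vectors of these patterns telescope to $\phi_k(z_{k^*}(\Gamma^{k^*}))$ on $T$. Hence
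\begin{equation}\label{eq:telescope}
 \Big|\sum_{i\in I}\sigma_i\phi_k(y_i)-\sum_{l=k}^{k^*}\ip{\sigma}{v_{P^l}}\Big|\le|T|\cdot Ct_k^{p-1}t_{k^*}\le Ct_k^p .
\end{equation}

The entries of $v_{P^l}$ are at most $Ct_k^{p-1}t_l$ in absolute value. For $l=k$ this follows from the bound on $\phi_k$. For $l>k$ it follows from the Lipschitz bound, since the two arguments of $\phi_k$ differ by at most $6t_l$ on $T$. Therefore
$$
 \|v_{P^l}\|_2\le C\sqrt\lambda\,t_k^{p/2-1}t_l,\qquad H(P^l)\le C\big(h_l/t_k^2+g_k/t_l^2\big),
$$
and (\ref{eq:balanced}) gives
$$
 |\ip{\sigma}{v_{P^l}}|\le C\sqrt\lambda\,t_k^{p/2-1}\big(2^{k-l}\sqrt{h_l}+\sqrt{g_k}\big).
$$
We have $h_l\le2^{l-k}h_k$, and there are $O(g_k)$ values of $l$. Summing over $l$ and using (\ref{eq:telescope}), we get
$$
 \Big|\sum_{i\in I}\sigma_i\phi_k(y_i)\Big|\le C\sqrt\lambda\;2^{-k(p/2-1)}\Big(\sqrt{\min(2^k,\log m)}+(k+\log\lambda)^{3/2}\Big).
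$$

We now sum over $k$. Since $p>2$, the second term in the parentheses contributes $O(\sqrt\lambda\log^{3/2}\lambda)$. For the first term, the quantity $2^{-k(p/2-1)}\sqrt{\min(2^k,\log m)}$ equals $2^{k(3-p)/2}$ as long as $2^k\le\log m$, and decreases geometrically afterwards. In each of the three ranges of $p$, its sum over $k$ is $O(\sqrt{\Lambda(m)})$. Moreover $\log m\le C(\log2n+\log\lambda)$, so $\Lambda(m)\le C(\Lambda(n)+\log^3\lambda)$. Since $|y_i|\le1$, we conclude that
$$
 \Big|\sum_{i\in I}\sigma_i|y_i|^p\Big|\le C\sqrt{\lambda\,\big(\Lambda(n)+\log^3\lambda\big)} .
$$
Step 3 changes the left side by at most $\delta\lambda\le1$, and step 4 does not change it. After these steps it equals $\big|\|\tilde Ax\|_p^p-\|Ax\|_p^p\big|$, where $x$ is the vector defining $y$. This proves the claim for all $x$ with $\|Ax\|_p^p=\lambda$, and hence for all $x$ by scaling.
\end{proof}

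\subsection{The Algorithm}

Algorithm~\ref{alg:sparsify} repeats the sampling step until the density falls to a threshold. In it, $C_3$ is a sufficiently large constant.

\begin{algorithm}[h]
\underline{Input:} Matrix $A$ with $n$ columns, parameter $\epsilon\in(0,1/2]$

\underline{Output:} Matrix $\tilde A$
\begin{algorithmic}[1]
\STATE Let $\lambda_0:=C_3\,\epsilon^{-2}\big(\Lambda(n)+\log^3(2/\epsilon)\big)$ and $\tilde A:=A$
\STATE While the density of $\tilde A$ exceeds $\lambda_0$, let $\tilde A:=\textsc{LocalSample}(\tilde A)$
\STATE Return $\tilde A$
\end{algorithmic}
\caption{\textsc{LocalSparsify}}\label{alg:sparsify}
\end{algorithm}

\begin{theorem}\label{th:main}
For every $p>2$, \textsc{LocalSparsify} runs in expected polynomial time and returns a matrix with
$$
 O\!\left(\frac{n^{p/2}}{\epsilon^2}\Big(\Lambda(n)+\log^3\frac2\epsilon\Big)\right)
$$
rows. With probability at least $1-1/(20n^2)$ it is an $\epsilon$-sparsifier of $A$. In particular, for $p>3$ every matrix with $n$ columns has an $\epsilon$-sparsifier with $O(n^{p/2}\epsilon^{-2}\log^3(2/\epsilon))$ rows.
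\end{theorem}

\begin{proof}
The output has at most $4(2n)^{p/2}\lambda_0$ rows, and by Theorem~\ref{th:sample} there are $O(\log m)$ rounds. The inputs to the rounds have distinct numbers of rows, each at least $16n$. So the probability that some round fails is at most $\sum_{r\ge16n}10/r^3\le1/(20n^2)$.

Suppose that no round fails, and let $\eta(\lambda)$ be the error in Theorem~\ref{th:sample}. For $\lambda\ge\lambda_0$ we have $\log^3\lambda\le C(\lambda/\lambda_0)^{1/2}\log^3\lambda_0$, and so $\eta(\lambda)\le C(\lambda_0/\lambda)^{1/4}\eta(\lambda_0)$. The densities of the inputs exceed $\lambda_0$ and decrease by a factor of at least $32/29$ per round. Hence the errors of all rounds sum to $O(\eta(\lambda_0))$. Since
$$
 \log^3\lambda_0\le C\big(\log^3C_3+\Lambda(n)+\log^3(2/\epsilon)\big),
$$
this sum is at most $\epsilon/2$ for large $C_3$. The product of the approximation factors then lies between $1-\epsilon/2$ and $e^{\epsilon/2}\le1+\epsilon$.
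\end{proof}

\section{Improved embeddings of subspaces of $L_p$}

\textbf{The embedding problem.} Let $N_p(n,\epsilon)$ be the least $N$ such that every $n$-dimensional subspace of real $L_p$ embeds linearly into $\ell_p^N$ with distortion at most $1+\epsilon$. For $p>2$ and fixed $\epsilon$, the bounds of \cite{BDGJN77,FLM77,BLM89} place it between constant multiples of $n^{p/2}$ and $n^{p/2}\log n$.

\textbf{The new bound.} Theorem~\ref{th:main} closes this gap for $p>3$. We recall the known lower bound argument for completeness.

\begin{theorem}
For $p>2$ and $\epsilon\in(0,1/2]$ we have $N_p(n,\epsilon)=O\big(n^{p/2}\epsilon^{-2}(\Lambda(n)+\log^3(2/\epsilon))\big)$. For every fixed $p>3$ and fixed $\epsilon$,
$$
 N_p(n,\epsilon)=\Theta(n^{p/2}).
$$
\end{theorem}

\begin{proof}
Approximating a basis of the subspace by simple functions embeds it into some $\ell_p^m$ with distortion arbitrarily close to 1. The image is the column space of a matrix $A$, and we apply Theorem~\ref{th:main} to $A$ with parameter $\epsilon/4$.

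For the lower bound, $\ell_2^n$ is isometric to the subspace of $L_p$ spanned by $n$ independent Gaussians. An embedding of it into $\ell_p^N$ with distortion at most 2 gives vectors $f_1,\ldots,f_N$ with $1\le\sum_i|\ip{f_i}{x}|^p\le2^p$ for all unit vectors $x$. The upper bound implies $\|f_i\|_2\le2$. Averaging the lower bound over the unit sphere then gives $1\le CNn^{-p/2}$.
\end{proof}

\section{Concluding Remarks}

{\bf Remark 1.} We do not settle the range $2<p\le3$. The obstacle is Lemma~\ref{lem:kernel}, which pays a factor of $2^{O(1/t)}$ in the column norms for accuracy $t$. Its proof uses only that $\nu$ is a seminorm. A version that exploits the geometry of $\ell_p$ might reach smaller exponents.

{\bf Remark 2.} We do not claim that the dependence on $\epsilon$ is optimal. The factor $\log^3(2/\epsilon)$ comes from the $O(\log\lambda)$ accuracies in (\ref{eq:telescope}), and from the $O(\log\lambda)$ bits needed to name an index at each of them.

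{\bf Remark 3.} Applying Theorem~\ref{th:main} to the matrix $[A\ \,b]$ preserves $\|Ax-b\|_p$ for every $x$. So for $p>3$ and fixed accuracy, $\ell_p$ regression in $n$ variables, with arbitrary constraints on $x$, reduces in randomized polynomial time to a weighted instance with $O(n^{p/2})$ of the original rows.

\end{document}
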